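\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[left=3cm,top=3cm,right=3cm,bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Qq}{\mathcal Q}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title{Cops and robbers on graphs without long cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the game of Cops and Robbers, a team of cops chases a robber along the edges of a graph. The cop number is the size of the smallest team that can always catch him. We ask how large the cop number of a connected graph can be when it has no path, or no cycle, of length greater than $p$. The known upper bounds are linear in $p$, and Clow and Meger conjectured that for paths linear growth does occur. We prove that $O(\sqrt p \log^{20} p)$ cops suffice, whatever the order of the graph. This is best possible up to the logarithmic factor, so in both cases the answer is $p^{1/2+o(1)}$.
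\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Graph searching asks how many agents are needed to stop an intruder who moves through a network. The size of the network is often a poor guide to the answer, since a huge network may leave the intruder little room to run. It is therefore natural to look for bounds in terms of structural parameters. In this paper the parameter is the length of a longest path or a longest cycle.

The game of \emph{Cops and Robbers} is played on a finite connected graph $G$. First $k$ \emph{cops} choose their vertices, and then the \emph{robber} chooses his. The two sides then take turns. In a turn, each member of the moving side may cross an edge or stay put. All positions are visible, and several cops may share a vertex. The cops win if one of them ever occupies the vertex of the robber. The least $k$ for which they can force a win is the \emph{cop number} $c(G)$, introduced by Aigner and Fromme~\cite{AF}. For background, see~\cite{BN}.

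Meyniel's conjecture (see~\cite{Fr}) states that $c(G)=O(\sqrt n)$ for connected graphs of order $n$. Incidence graphs of projective planes have cop number $\Omega(\sqrt n)$, by a result of~\cite{AF}. For a long time the best upper bound was $n2^{-(1-o(1))\sqrt{\log_2 n}}$, see~\cite{LP,SS}. Recently Erde~\cite{Er} obtained $O(n^{3/4}\log n)$; he reports that Geneson found essentially the same bound independently.

Less is known about parameters that may be much smaller than $n$. Joret, Kami\'nski and Theis~\cite{JKT} proved that graphs of treewidth $w$ have cop number at most $w/2+1$. Graphs with no cycle longer than $p$ have treewidth less than $p$~\cite{Bi}, and so their cop number is at most $(p+1)/2$. Clow and Meger~\cite[Conjecture~6.1]{CM} conjectured that there are graphs with longest path of length $p$ and cop number $\Omega(p)$. Bose, Esperet, Hodor, Joret, Micek and Rambaud~\cite{BEHJMR} asked which natural parameters admit a sublinear bound. They gave the bound $k2^{-(1-o(1))\sqrt{\log_2 k}}$ for graphs with a vertex cover of size $k$.

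\bigskip

We now state our results; the proofs are in Section~\ref{sec:proofs}. Logarithms are natural unless a base is shown, and all implicit constants are absolute.

\begin{theorem}\label{thm:main}
Let $p\ge3$, and let $G$ be a connected graph with no cycle of length greater than $p$. Then
$$
c(G)=O(\sqrt p\,\log^{20}p).
$$
\end{theorem}

A graph with no path longer than $p$ has no cycle longer than $p+1$. Together with the incidence graphs of projective planes, this gives the exact exponent in both problems. In particular, the conjecture of Clow and Meger is false.

\begin{corollary}\label{cor:exponent}
The largest cop number of a connected graph with no path of length greater than $p$ is $p^{1/2+o(1)}$. The same holds with cycles in place of paths.
\end{corollary}

Theorem~\ref{thm:main} also gives $O(\sqrt n\log^{20}n)$ for graphs of order $n$, and $O(\sqrt k\log^{20}k)$ for graphs with a vertex cover of size $k$, whose cycles have length at most $2k$.

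The proof rests on two further results. For $U\subseteq V(G)$, let $\diam(U)$ be the largest distance \emph{in $G$} between two vertices of $U$. A robber is \emph{confined to $U$} if he moves in $G[U]$; the cops may still use all of $G$. A team \emph{can guard} a set $X$ if, from any starting position and after a bounded time for preparation, it can ensure that every visit of the robber to $X$ is answered by immediate capture.

\begin{theorem}\label{thm:guard}
Let $b\ge2$ and $\ell\ge1$ be integers. Let $G$ be a connected graph, and let $X\subseteq U\subseteq V(G)$ with $|X|\le b$ and $\diam(U)\le\ell$. Then
$$
O\big(\sqrt{b\ell}\,\log^{16}(b\ell)\big)
$$
cops can guard $X$ against a robber confined to $U$.
\end{theorem}

The closest earlier result is due to Erde~\cite{Er}. He used entropy to show that one cop intercepts a random robber of known distribution with probability $\Omega(n^{-1/2})$, and then covered all walks of the robber greedily. We also use entropy, and we pay for the travel time of the cops by averaging, as he does. Here, however, the number of walks is not bounded by any function of $b$ and $\ell$. The main work is to show that the robber cannot use this freedom to adapt to all the cops at once.

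Theorem~\ref{thm:guard} is useful when $b\ell$ is not much larger than $p$. The next theorem will let us stay in this range. A set $Y$ is \emph{well-linked} in a graph $H$ if any two disjoint sets $Y_1,Y_2\subseteq Y$ are joined by $\min\{|Y_1|,|Y_2|\}$ vertex-disjoint paths of $H$.

\begin{theorem}\label{thm:cycle}
Let $H$ be a subgraph of a connected graph $G$, and suppose that $H$ has no cycle of length greater than $p$. Let $C$ be a cycle of $H$. Let $P_1,\dots,P_m$ be vertex-disjoint paths of $H$ with both ends on $C$ and with $\diam(V(P_i))\ge\rho>0$. If an end $y_i$ of each $P_i$ can be chosen so that $\{y_1,\dots,y_m\}$ is well-linked in $H$, then
$$
m\rho=O(p\log^5p).
$$
\end{theorem}

The paths may meet $C$ many times. The second half of the proof merges disjoint cycles in stages, each of which raises the minimum size by a factor of $3/2$ at a small total loss. Ma and Zhao~\cite{MZ} used a scheme of this kind to find long cycles in vertex-transitive graphs.

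\bigskip

We have not optimized the powers of the logarithm. We do not know whether $O(\sqrt p)$ cops suffice in Theorem~\ref{thm:main}; that would imply Meyniel's conjecture. The question from~\cite{BEHJMR} of whether the cop number is sublinear in the treedepth is not answered here either.

\section{Proofs}\label{sec:proofs}

We write $d$ for the distance in $G$, and $B(o,r)=\{v: d(o,v)\le r\}$. The set of vertices outside $A$ with a neighbour in $A$, in the graph under discussion, is $N(A)$. \emph{Disjoint} means vertex-disjoint. A \emph{round} is a move of the robber followed by a move of the cops. We may assume throughout that $p$ is large.

\subsection{Proof of Theorem~\ref{thm:main}}

In this subsection we assume Theorems~\ref{thm:guard} and~\ref{thm:cycle}. We also use two known results.

\begin{enumerate}
\item[(F1)] Suppose that some connected vertex sets of a graph pairwise intersect, and that no two vertices meet all of them. Then some cycle meets all of them (Birmel\'e, Bondy and Reed~\cite{BBR}).
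\item[(F2)] Let $A$ and $F$ be disjoint vertex sets of a graph, and consider the paths that have both ends in $A$ and meet $F$. Either $m$ of them are disjoint, or a set of at most $2m-2$ vertices meets all of them. This is the theorem on non-zero $A$-paths from~\cite{CGGGLS}, with the edges at $F$ labelled by distinct basis vectors of a binary vector space and all other edges by zero; see also~\cite{KKM}.
\end{enumerate}

The first lemma says that a small set either separates $X$ evenly or fails to do so only because of a set of small diameter.

\begin{lemma}\label{lem:separator}
There is a constant $C_1$ with the following property. Let $G$ be as in Theorem~\ref{thm:main}, let $H$ be a connected induced subgraph of $G$, and let $X\subseteq V(H)$. Call a set \emph{big} if it contains more than half of $X$. Let $0<\ell\le p$ and $b=\lceil C_1(p/\ell)\log^6p\rceil$. Then there is $Z\subseteq V(H)$ with $|Z|\le b$ such that one of the following holds.
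\begin{enumerate}
\item[(i)] No component of $H-Z$ is big.
\item[(ii)] The big component $D$ of $H-Z$ contains a connected set $W$ with $\diam(W)\le\ell$, such that each component of $D-W$ has exactly one neighbour in $W$ and is not big.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (i) fails for every $Z$ with $|Z|\le b$, and let $\beta(Z)$ be the vertex set of the big component of $H-Z$. These sets pairwise intersect, and $\beta(Z')\subseteq\beta(Z)$ when $Z\subseteq Z'$. By (F1), some cycle $C$ meets all of them.

We first find a large well-linked subset of $C$, by the usual uncrossing argument for tangles~\cite{RS10}. Let $Y\subseteq V(C)$ be maximal subject to
\begin{equation}\label{eq:free}
|Y\setminus\beta(Z)|\le|Z|\qquad\text{whenever }|Z|\le b.
\end{equation}
Suppose that $|Y|\le b/2$. Call $Z$ \emph{tight} if equality holds in~\eqref{eq:free}. The empty set is tight, and tight sets have size at most $b/2$. Take a tight $Z$ with $A=\beta(Z)$ minimal, and take $u\in V(C)\cap\beta(Z\cup Y)$. Then $u\in A\setminus Y$. By maximality of $Y$, there is a tight $Z'$ with $u\notin A'=\beta(Z')$.

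The sets $Z_1=N(A\cap A')$ and $Z_2=N(A\cup A')$ lie in $Z\cup Z'$. We have $\beta(Z_2)=A\cup A'$. Also $\beta(Z_1)\subseteq A\cap A'$, since $A\cap A'$ is a union of components of $H-Z_1$ and contains $\beta(Z\cup Z')$. By~\eqref{eq:free} and the submodularity of $|N(\cdot)|$,
\begin{align*}
|Z|+|Z'|&=|Y\setminus(A\cap A')|+|Y\setminus(A\cup A')|\\
&\le|Y\setminus\beta(Z_1)|+|Y\setminus\beta(Z_2)|\le|Z_1|+|Z_2|\le|Z|+|Z'|.
\end{align*}
So $Z_1$ is tight and $\beta(Z_1)\subseteq A\setminus\{u\}$, a contradiction. Hence $|Y|>b/2$, and we pass to a subset with $|Y|=\lceil b/2\rceil$. If a set $Z$ of at most $b$ vertices separates $Y_1\subseteq Y$ from $Y_2\subseteq Y$, then one of these sets misses $\beta(Z)$. Thus $Y$ is well-linked, by~\eqref{eq:free} and Menger's theorem.

Put $m=\lfloor|Y|/20\rfloor\ge b/50$ and $\rho=\ell/(4\log_2p)$. If $C_1$ is large, then Theorem~\ref{thm:cycle} shows that
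\begin{equation}\label{eq:noears}
\text{$H$ has no $m$ disjoint paths $P$ with both ends in $Y$ and $\diam(V(P))\ge\rho$.}
\end{equation}

Start with $Y'=Y$ and repeat the following until $Y'$ is empty. Pick $o\in Y'$. As $|Y|\le p$, there is an integer $0\le i\le\log_2p$ with
$$
|Y'\cap B(o,(i+1)\rho)|\le2|Y'\cap B(o,i\rho)|.
$$
Call $Y'\cap B(o,i\rho)$ a \emph{cluster}, and delete $B(o,(i+1)\rho)$ from $Y'$. The clusters cover at least half of $Y$, and any two are at distance more than $\rho$. If all of them had size less than $|Y|/6$, we could group them into two sets of size at least $|Y|/6$. Linking these sets would contradict~\eqref{eq:noears}. So some cluster $A$ has $|A|\ge|Y|/6\ge3m$, and $A\subseteq B(o,\ell/4)$ for some $o$.

Apply (F2) to $A$ and $F=V(H)\setminus B(o,\ell/2)$. By~\eqref{eq:noears}, some $Z$ with $|Z|\le2m-2$ meets every path that has both ends in $A$ and meets $F$. Let $D=H[\beta(Z)]$. By~\eqref{eq:free}, $D$ contains at least two vertices of $A$. Add to $D$ a new vertex adjacent to all of $A\cap V(D)$. Since $D$ is connected, the new edges lie in a single block. Let $W$ be the set of old vertices of this block.

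The set $W$ is connected, and each of its vertices lies on a path of $D$ with both ends in $A$. Hence $W\subseteq B(o,\ell/2)$. Each component of $D-W$ has exactly one neighbour $v$ in $W$, so it is a component of $H-(Z\cup\{v\})$. It misses $A$, whereas $\beta(Z\cup\{v\})$ meets $A$ by~\eqref{eq:free}. So it is not big, and (ii) holds.
\end{proof}

For a connected set $U$, let $c(U)$ be the least number of cops that can catch a robber confined to $U$. Their starting positions do not matter, as $G$ is connected. Let $f(\ell)$ be the maximum of $c(U)$ over connected sets with $\diam(U)\le\ell$. The next strategy follows the standard construction of a tree-decomposition from balanced separators~\cite{RS13}.

\begin{lemma}\label{lem:step}
Let $\ell$ and $b$ be as in Lemma~\ref{lem:separator}, and let $U$ be connected. Suppose that $k$ cops can guard any set of at most $6b$ vertices of $U$ against a robber confined to $U$. Then $c(U)\le f(\ell)+2k+1$.
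\end{lemma}

\begin{proof}
Let $H=G[U]$. Suppose that a first team of $k$ cops is guarding a set $X$ with $|X|\le4b$, and that the robber is in a component $R$ of $H-X$. Initially $X=\emptyset$. It is enough to reach a position of the same kind with a smaller $R$.

Pick $u\in R$ and take $Z$ from Lemma~\ref{lem:separator}. A second team of $k$ cops starts to guard $X\cup Z\cup\{u\}$. Once it is ready, the robber is trapped in a component $D$ of $H-Z$. If $D$ is not big, put $D'=D$ and $v=u$.

If $D$ is big, take $W$ from (ii). Map $D$ to $W$ by fixing $W$ and sending each component of $D-W$ to its neighbour in $W$. The image of the robber moves like a robber confined to $W$. So $f(\ell)$ further cops catch it, at a vertex $v$ say, and one cop then stays on $v$. Unless the robber is caught, he is now trapped in a component $D'$ of $D-W$ whose neighbour in $W$ is $v$.

In both cases $D'$ is not big, and $N(D')\subseteq Z\cup\{v\}$. Put
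$$
X'=(X\cap D')\cup Z\cup\{u,v\}.
$$
Then $|X'|\le3b+2\le4b$, and all of $X'$ is currently guarded. The first team now takes over the guarding of $X'$, and when it is ready the other cops are released. The robber's component of $H-X'$ lies in $D'$ and misses $X\cup\{u\}$. It is therefore a proper subset of $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:step} with $U=V(G)$ and $\ell=p$, guarding each set by occupying it. This gives $c(G)\le f(p)+O(\log^6p)$.

Now let $1/2\le\ell\le p/2$, and let $U$ be connected with $\diam(U)\le2\ell$. Since $b\ell=O(p\log^6p)$, Theorem~\ref{thm:guard} lets us take $k=O(\sqrt p\log^{19}p)$ in Lemma~\ref{lem:step}. Hence
$$
f(2\ell)\le f(\ell)+O(\sqrt p\log^{19}p).
$$
As $f(\ell)=1$ for $\ell<1$, the theorem follows after $O(\log p)$ halvings.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:guard}}

We write $\mathrm H$, $\mathrm I$ and $\KL$ for entropy, mutual information and Kullback--Leibler divergence. Products of vectors are taken coordinatewise, and $|v|$ is the sum of the coordinates of $v$.

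We begin with an exponential supermartingale bound. It applies to a member of a family of processes that is selected after all randomness has been seen.

\begin{lemma}\label{lem:select}
Let $\Ff_0\subseteq\dots\subseteq\Ff_{n+1}$ be a filtration and let $0<\eps<1$. For each $\alpha$ in a countable set and each $1\le i\le k$, let $F^{\alpha,i}_u\in[0,B]$ be $\Ff_{u+1}$-measurable $(0\le u\le n)$, and let $D^{\alpha,i}_u\ge0$ be $\Ff_u$-measurable $(1\le u\le n)$. Suppose that $F^{\alpha,1}_u,\dots,F^{\alpha,k}_u$ are independent given $\Ff_u$. Put
$$
S^\alpha=\sum_i\E[F^{\alpha,i}_0\mid\Ff_0],\qquad D^\alpha=\sum_{i,u}D^{\alpha,i}_u.
$$
Let $\omega(\alpha)>0$ with $\sum_\alpha\omega(\alpha)\le1$, let $\alpha^*$ be an arbitrary random index, and let $c=\E\log(1/\omega(\alpha^*))$.
\begin{enumerate}
\item[(a)] If always $\E[F^{\alpha,i}_u\mid\Ff_u]\ge F^{\alpha,i}_{u-1}-D^{\alpha,i}_u$, and $F^{\alpha^*,i}_n=0$ for all $i$, then
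$$
\E D^{\alpha^*}\ge(1-\eps)\big(\E S^{\alpha^*}-Bc/\eps\big).
$$
\item[(b)] If always $\E[F^{\alpha,i}_u\mid\Ff_u]\le F^{\alpha,i}_{u-1}-D^{\alpha,i}_u$, then
$$
\E D^{\alpha^*}\le(1+\eps)\big(\E S^{\alpha^*}+Bc/\eps\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=\eps/B$, and omit superscripts. In cases (a) and (b) respectively,
\begin{align*}
\E[1-\lambda F_u\mid\Ff_u]&\le(1-\lambda F_{u-1})\,e^{\lambda D_u/(1-\eps)},\\
\E[1+\lambda F_u\mid\Ff_u]&\le(1+\lambda F_{u-1})\,e^{-\lambda D_u/(1+\eps)}.
\end{align*}
By conditional independence, $\E Z^\alpha\le1$, where respectively
$$
Z^\alpha=e^{\lambda S^\alpha-\lambda D^\alpha/(1-\eps)}\prod_i(1-\lambda F_n^{\alpha,i}),\qquad
Z^\alpha=e^{\lambda D^\alpha/(1+\eps)-\lambda S^\alpha}\prod_i(1+\lambda F_n^{\alpha,i}).
$$
Jensen's inequality gives $\E\log(\omega(\alpha^*)Z^{\alpha^*})\le\log\sum_\alpha\omega(\alpha)\E Z^\alpha\le0$. So $\E\log Z^{\alpha^*}\le c$, and both claims follow.
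\end{proof}

The main step is to guard a set during one window of time.

\begin{lemma}\label{lem:window}
Let $N$ be sufficiently large, $L=\log N$ and $J=\lceil L\rceil$. Let $\diam(U)\le\ell$ and $J\ell\le T\le N$. Let $\Lambda\subseteq U\times\{J\ell,\dots,T\}$ be a set of $M$ \emph{targets}, where $1\le M\le N$. A robber confined to $U$ starts at $r_0$ and moves to $r_t$ in round $t$. Then $O(\sqrt ML^{15})$ cops, starting anywhere in $U$, can ensure that whenever $(r_t,t)\in\Lambda$, a cop is on $r_t$ at the end of round $t$.
\end{lemma}

In the proof, each cop walks along a simulated copy of the robber's walk and steers it towards the targets that the real robber is likely to reach. We attach a cost to the steering. If the robber escapes, the cost per cop is at least about $\log K$, where $K$ is roughly the number of cops. By a symmetry between the robber and the copy, it is at most about $\frac12\log M$. To prove the second bound against an adaptive robber, we describe his behaviour by small random samples of targets.

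\begin{proof}
Let $C_0$ be a large constant, and put
$$
\eps=1/L,\quad K=C_0\sqrt M,\quad K'=KL^5,\quad B=2K'L^3,\quad k=\lceil KL^{14}\rceil.
$$
We take $N$ so large that $K\le N$. The implicit constants below do not depend on $C_0$. We use $J$ teams of $k$ cops each, and all $T$ rounds are played out regardless of captures.

Suppose that these cops cannot achieve their aim. The game is finite, so the robber has a deterministic strategy that always produces a target $(r_t,t)\in\Lambda$ with no cop on $r_t$ at the end of round $t$. Fix this strategy, and let $\xi$ be the first such target.

\medskip\noindent\emph{Step 1: records and forecasts.}
In each round $t\ge0$, every cop writes down a symbol, and the symbols determine the cops' moves. (Nobody moves in round $0$.) The \emph{record} $h_t$ consists of the walk $r_0,\dots,r_t$ and the symbols of rounds $0,\dots,t-1$. Let $\Hh_t$ be the set of all such records, with any walk from $r_0$ in $G[U]$ and any symbols. A symbol of round $t$ is a blank, a vertex of $U$, or an element of $\Hh_t$. By induction, each $\Hh_t$ is finite.

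Let $\Omega$ be the set of pairs $(h_T,x)$ in which $x\in\Lambda$ has the form $(r_t,t)$ for the walk in $h_T$. Every play gives a pair $(h_T,\xi)\in\Omega$. Let $\eta=N^{-10}$. A \emph{forecast} is a distribution $\Prob$ for $(h_T,\xi)$ on $\Omega$ that gives each element probability at least $\eta/|\Omega|$. Put
$$
a_t(x)=\Prob(\xi=x\mid h_t).
$$

\medskip\noindent\emph{Step 2: the strategy given by a forecast.}
For $w\ge0$ let
$$
\varphi(w)=w\log(1+K/w),\qquad\psi(w)=\max\{\varphi(w)-w,0\},
$$
where $\varphi(0)=0$. Then $0\le\psi\le\varphi\le K$, and $\psi(w)=0$ for $w\ge K$. Fix a continuous $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,K]$ and $0$ on $[2K,\infty)$.

Consider a cop of team $j\in\{0,\dots,J-1\}$, and let $s=j\ell$. He waits until round $s$. Then he draws a record $h'\in\Hh_{s+\ell}$, his \emph{copy}, from $\Prob(\cdot\mid h_s)$, and writes down the last vertex of its walk. He goes to this vertex by round $s+\ell$, and in that round he writes down $h'$. His \emph{weights} are now
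$$
w(x)=\Prob(h'\mid h_s,\xi=x)/\Prob(h'\mid h_s)\qquad(x\in\Lambda),
$$
with $w(x)=0$ if $a_s(x)=0$.

In each round $t>s+\ell$, until he retires, he takes a \emph{step} as follows. He holds a copy $h'\in\Hh_{t-1}$ and weights $w$. For $x$ with $\Prob(h',\xi=x)>0$, let
$$
\kappa_x(e)=\Prob(h_t=e\mid h_{t-1}=h',\ \xi=x).
$$
Here $e$ ranges over the extensions of $h'$ in $\Hh_t$ that have positive probability. For a distribution $q$ on these extensions, put
$$
D_x(q)=w(x)\KL\Big(\kappa_x\ \Big\|\ \frac{w(x)\kappa_x+Kq}{w(x)+K}\Big),
$$
with $D_x(q)=0$ if $w(x)=0$. Expanding the logarithms gives
\begin{equation}\label{eq:drift}
\sum_{e:\,q(e)>0}q(e)\,\varphi\Big(\frac{w(x)\kappa_x(e)}{q(e)}\Big)=\varphi(w(x))-D_x(q).
\end{equation}
In particular, $0\le D_x(q)\le K$. The cop computes
$$
\mu=\sum_xa_t(x)\psi(w(x)),\qquad\nu=\sum_xa_t(x)\min\{w(x),K'\},
$$
and lets $\sigma$ be the point of $[0,1]$ nearest to $3+\nu-\mu$. With probability $\sigma$ he \emph{retires}: he sets $w=0$, and from then on he stands still and writes blanks. Otherwise he takes the distribution $q$ that minimizes
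\begin{equation}\label{eq:cost}
\sum_xa_t(x)\chi(w(x))D_x(q).
\end{equation}
He draws $e$ from $q$, writes it down, makes it his copy, and moves to the last vertex of its walk. He then replaces each $w(x)$ by $w(x)\kappa_x(e)/q(e)$. All cops use independent randomness. The \emph{cost} $g$ of the step is the minimum of~\eqref{eq:cost} if $\sigma<1$, and $0$ if $\sigma=1$.

The minimizer is unique when $\sigma<1$. Indeed, then $\mu>0$, so some $x$ has $a_t(x)\chi(w(x))w(x)>0$. The function~\eqref{eq:cost} is strictly convex and strictly decreasing in the coordinates $q(e)$ with $\kappa_x(e)>0$ for some such $x$, and it does not depend on the others.

All these quantities are functions of $h_t$. We extend them to all records by treating a cop as retired once he has written a symbol of probability zero.

Let $\Prob^\circ$ be the distribution of the resulting play. The probability of a play is a product of probabilities of symbols. Each factor is continuous in the forecast wherever the earlier factors are positive, because all forecasts have the same support and the minimizers are unique. The factors are bounded, so the product is continuous everywhere. By Brouwer's theorem, we may choose the forecast so that on $\Omega$
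$$
\Prob=(1-\eta)\Prob^\circ+\eta\cdot(\text{uniform distribution}).
$$
(Fixed points are used similarly in calibrated forecasting~\cite{KF}.) Write $\E$ and $\E^\circ$ for the two expectations. For a function of $(h_T,\xi)$ with values in $[0,N^9]$, they differ by at most $1$. For a non-negative function, $\E^\circ\le(1+\eps)\E$. We always apply Lemma~\ref{lem:select} under $\Prob^\circ$, and use these two facts to state the outcome under $\Prob$.

By the chain rule, $\sum_{j<J}\mathrm I(\xi;h_{(j+1)\ell}\mid h_{j\ell})\le\log M\le J$. So some $s=j\ell$ satisfies
\begin{equation}\label{eq:quiet}
\mathrm I(\xi;h_{s+\ell}\mid h_s)\le1.
\end{equation}
From now on we consider only team $j$, and $\sum_{\rm steps}$ runs over all steps of its $k$ cops. In Lemma~\ref{lem:select} we take $n=T-s-\ell$. We let $\Ff_0$ be generated by $h_s$, let $\Ff_u$ be generated by $h_{s+\ell+u}$ for $1\le u\le n$, and let $\Ff_{n+1}$ be generated by the whole play. The variable $F_u^{\alpha,i}$ will be a function of the copy and the weights of cop $i$ after round $s+\ell+u$.

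\medskip\noindent\emph{Step 3: the cost is large.}
Suppose that a cop ends a play with $w(\xi)>0$. Then he never retired, and his final copy $h'$ has $\Prob(h',\xi)>0$. So the walk of $h'$ passes through the target $\xi$. He has followed this walk since round $s+\ell\le J\ell$, which contradicts the definition of $\xi$. Hence every cop ends with $w(\xi)=0$.

Apply Lemma~\ref{lem:select}(a) with indices $x\in\Lambda$, $\omega=1/M$, $\alpha^*=\xi$ and $F=\psi(w(x))$. The expectation of $w(x)$ does not increase in a step. So by~\eqref{eq:drift}, the expected decrease of $F$ in a step is at most
$$
\sigma\psi(w(x))+\one[\sigma<1]\,\chi(w(x))D_x(q).
$$
Given $h_t$, the expectation of this quantity at $x=\xi$ is $\sigma\mu+g$. Since $\psi(w)\ge w(\log K-\log w-1)$, the initial weights give
$$
\E S^\xi\ge k\big(\log K-1-\mathrm I(\xi;h_{s+\ell}\mid h_s)\big)\ge k(\log K-2),
$$
by~\eqref{eq:quiet}. The error term in the lemma is at most $KL^2\le k$. Hence
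$$
\E\sum_{\rm steps}(\sigma\mu+g)\ge(1-\eps)k\log K-O(k).
$$

Now $\sigma\mu\le3\sigma+\sigma\nu$. Each cop retires at most once, so $\E\sum_{\rm steps}\sigma=O(k)$. Lemma~\ref{lem:select}(b), with $F=\min\{w(x),K'\}$ and with $D$ equal to $\sigma$ times the previous value of $F$, gives $\E\sum_{\rm steps}\sigma\nu=O(k+K'L^2)=O(k)$. As $\eps\log K\le1$, we conclude that
\begin{equation}\label{eq:lower}
\E\sum_{\rm steps}g\ge k\log K-O(k).
\end{equation}

\medskip\noindent\emph{Step 4: sampling the targets.}
We first replace $a_t$ by a vector that changes rarely. Put $z_0=a_0$. For $t\ge1$, put $z_t(x)=a_t(x)$ if $|a_t(x)-z_{t-1}(x)|>\eps z_{t-1}(x)$, and $z_t(x)=z_{t-1}(x)$ otherwise. Let $y_t(x)=(1-\eps)z_t(x)\one[z_t(x)\ge N^{-3}]$ and $y_{-1}=0$. Then
\begin{gather}
y_t(x)\le a_t(x)\le(1+3\eps)y_t(x)+2N^{-3},\label{eq:approx}\\
\E\Big[\max_{u\ge t}y_u(x)\ \Big|\ h_t\Big]\le O(L)\,a_t(x),\label{eq:doob}\\
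\E\sum_{t,x}|y_t(x)-y_{t-1}(x)|=O(L^3).\label{eq:variation}
\end{gather}
The first of these is immediate. For the second, $a_t(x)$ is a martingale, and positive values of $y_u(x)$ are at least $N^{-3}/2$. So Doob's inequality bounds the left side by
$$
\int_0^1\frac{a_t(x)}{\max\{\lambda,N^{-3}/2\}}\,d\lambda.
$$
For the third, a change of $z_t(x)$ from $z$ to $z'$ has $|z'-z|\ge\eps(z+z')/3$. It contributes at most
$$
z+z'\le O(L^2)(\sqrt{z'}-\sqrt z)^2\le O(L^2)\big(z'\log(z'/z)-z'+z\big).
$$
By optional stopping, the last bracket, summed over all changes at $x$, has expectation at most $-a_0(x)\log a_0(x)$. Summing over $x$ gives~\eqref{eq:variation}.

Take a Poisson process of unit intensity on $\Lambda\times[0,\infty)$, independent of everything else. Let $\Theta$ be the set of powers of two in $[1,KL^3]$, so that $|\Theta|=O(L)$. For $\theta\in\Theta$, let $n_t^\theta(x)$ be the number of points in $\{x\}\times[0,\theta y_t(x)]$. These samples are used only in the analysis.

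For $h'\in\Hh_{t-1}$ and a vector $v\ge0$ supported on the targets for which $\kappa_x$ is defined, put
$$
\Gamma(h',v)=\min_Q\sum_xv(x)\KL(\kappa_x\,\|\,Q).
$$
The minimum is attained at $Q=\sum_xv(x)\kappa_x/|v|$. It equals $|v|$ times the mutual information between a target $x$ drawn from $v/|v|$ and an extension drawn from $\kappa_x$. As a function of $v$, it is homogeneous, non-decreasing and concave, and so also superadditive.

Let $\mathbf n=(n_0,\dots,n_T)$ be a fixed sequence of non-negative integer vectors on $\Lambda$. Define
$$
\Delta^1_t(h',w)=\Gamma(h',n_tw),\qquad
\Delta^\theta_t(h',w)=\Gamma(h',n_tw)-2\E\Gamma(h',n_t'w)\quad(\theta\ge2),
$$
where $n'_t$ keeps each unit of $n_t$ independently with probability $1/2$. By superadditivity, $0\le\Delta_t^\theta(h',w)\le\Gamma(h',n_tw)$. Define also $V^\theta_{T+1}=0$ and
$$
V_t^\theta(h',w)=\Delta^\theta_t(h',w)+\sum_eV^\theta_{t+1}\big(e,(w(x)\kappa_x(e))_x\big).
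$$
These functions are homogeneous in $w$. By monotonicity of $\Gamma$ and the chain rule for mutual information,
\begin{equation}\label{eq:Vbound}
V_t^\theta(h',w)\le L\sum_xw(x)\max_{u\ge t}n_u(x).
\end{equation}

By homogeneity, whatever $\sigma$ and $q$ are, the expectation of $V^\theta_{t+1}$ after a step in round $t$ is at most $V^\theta_t-\Delta^\theta_t$. So $F=\min\{V^\theta,B\}$ and $D=\Delta_t^\theta\one[V_t^\theta\le B]$ satisfy the hypothesis of Lemma~\ref{lem:select}(b), with the sequences $\mathbf n$ as indices.

Let $\|\mathbf n\|=\sum_{t,x}|n_t(x)-n_{t-1}(x)|$, where $n_{-1}=0$. At most $(4N^2)^i$ sequences have $\|\mathbf n\|=i$, so we may take $\omega(\mathbf n)=(8N^2)^{-\|\mathbf n\|-1}$. We select the index $(n_t^\theta)_t$, and from now on $\Delta^\theta$ and $V^\theta$ refer to this sequence. By~\eqref{eq:variation}, $c=O(\theta L^4)$. Let $S_\theta$ be the corresponding value of $S^{\alpha^*}$. Divide the conclusion of the lemma by $\theta$ and sum over $\Theta$. Since $BL^6=O(k)$, we get
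\begin{equation}\label{eq:sampled}
\E\sum_{\rm steps}\sum_{\theta\in\Theta}\frac{\Delta_t^\theta\one[V_t^\theta\le B]}\theta\le(1+O(\eps))\sum_{\theta\in\Theta}\frac{\E S_\theta}\theta+O(k).
\end{equation}

\medskip\noindent\emph{Step 5: symmetry.}
Let $w_{h'}(x)=\Prob(h'\mid h_s,\xi=x)$, with $w_{h'}(x)=0$ if $a_s(x)=0$. Unfolding the definition of $V^\theta$ gives
$$
S_\theta=k\sum_{t>s+\ell}\ \sum_{h'\in\Hh_{t-1}}\Delta^\theta_t(h',w_{h'}).
$$
Given the record, a random half of $n^\theta_t$ is distributed as $n_t^{\theta/2}$. So the expectation of $\sum_\theta\Delta^\theta_t(h',w)/\theta$ over the Poisson process telescopes to that of $\Gamma(h',n_t^\theta w)/\theta$ with $\theta=\max\Theta$. By concavity and~\eqref{eq:approx}, this is at most $\Gamma(h',a_tw)$.

Let $(h'_t)$ be a second record which, given $h_s$ and $\xi$, is independent of $(h_t)$ and has the same distribution under $\Prob$. Then $a_t(x)w_{h'}(x)$ is the probability that $\xi=x$ and $h'_{t-1}=h'$, given $h_t$. Therefore
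$$
\sum_{\theta\in\Theta}\frac{\E S_\theta}\theta\le k\sum_{t>s+\ell}\mathrm I(\xi;h_t'\mid h_t,h'_{t-1}).
$$
Conditional independence, and then the symmetry of the two records, give
\begin{align*}
\mathrm I(\xi;h_t'\mid h_t,h'_{t-1})&=\mathrm H(h'_t\mid h_t,h'_{t-1})-\mathrm H(h'_t\mid\xi,h'_{t-1})\\
&\le\mathrm I(\xi;h'_t\mid h_{t-1},h'_{t-1})=\mathrm I(\xi;h_t\mid h_{t-1},h'_{t-1}).
\end{align*}
The first and last expressions add up to $\mathrm H(\xi\mid h_{t-1},h'_{t-1})-\mathrm H(\xi\mid h_t,h'_t)$. (Compare the conservation law for directed information~\cite{MM}.) Summing over $t$,
\begin{equation}\label{eq:half}
\sum_{\theta\in\Theta}\frac{\E S_\theta}\theta\le\frac k2\log M.
\end{equation}

\medskip\noindent\emph{Step 6: the samples detect the cost.}
We claim that every step in round $t$ satisfies
\begin{equation}\label{eq:detect}
g\le(1+O(\eps))\sum_{\theta\in\Theta}\frac{\E\big[\Delta^\theta_t\one[V_t^\theta\le B]\ \big|\ h_t\big]}\theta+O(1/N).
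\end{equation}
Condition on $h_t$ throughout. We may assume that $\sigma<1$, so $2+\nu<\mu\le K$. Let $\theta^*$ be the least power of two with $\theta^*\mu\ge KL^3$. Then $\theta^*\in\Theta$ and $\theta^*\nu\le2\eps^2K'$.

Call a target $x$ \emph{moderate} if $w(x)<K'$. Fix $\theta\le\theta^*$. Let $\bar n$ be the restriction of $n^\theta_t$ to the moderate targets, let $W=|\bar nw|$, and let $\bar\Delta^\theta$ be $\Delta^\theta_t$ computed from $\bar n$. Put
$$
R=\sum_x\Big(\max_{u\ge t}n^\theta_u(x)-\bar n(x)\Big)\min\{w(x),K'\}.
$$
This variable depends only on the later records and on the Poisson points outside the region that defines $\bar n$. So it is independent of $\bar n$. By~\eqref{eq:doob}, $\E R=O(L\theta\nu)=O(\eps K')$. Hence $R<K'$ with probability $1-O(\eps)$. In that case the samples $n^\theta_u$ with $u\ge t$ contain only moderate targets. Then $\Delta^\theta_t=\bar\Delta^\theta$, and $V_t^\theta\le L(W+K')$ by~\eqref{eq:Vbound}. It follows that
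$$
\E\big[\Delta_t^\theta\one[V_t^\theta\le B]\big]\ge(1-O(\eps))\,\E\big[\bar\Delta^\theta\one[W\le K'L^2]\big].
$$
We have $\bar\Delta^\theta\le LW$ and $\E e^{W/K'}\le\exp(2\theta\nu/K')\le2$. So removing the last indicator changes the expectation by at most $N^{-2}$. Now sum over $\theta\le\theta^*$ and telescope as in Step~5. With $\bar n$ and $W$ referring to $\theta^*$ from now on,
\begin{equation}\label{eq:top}
\sum_{\theta\in\Theta}\frac{\E\big[\Delta_t^\theta\one[V_t^\theta\le B]\big]}\theta\ge(1-O(\eps))\frac{\E\Gamma(h',\bar nw)}{\theta^*}-\frac1N.
\end{equation}

Next we show that $W\ge K$ is likely. We have $\psi(w)\le1+3Lw$, because $\varphi(w)\le\sqrt{wK}\le1$ for $w\le1/K$, and $\log(1+K^2)\le3L$. Together with $\mu>2$ and~\eqref{eq:approx}, this gives
$$
\sum_{x:\,w(x)<K}y_t(x)w(x)\ge\frac\mu{7L}.
$$
So the targets with $w(x)<K$ contribute at least $KL^2/7$ to $\E W$. Hence
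$$
\Prob(W<K)\le\E\exp(1-W/K)\le\exp(1-L^2/14)\le\eps.
$$

Let $Q=\sum_x\bar n(x)w(x)\kappa_x/W$, with $Q$ arbitrary if $W=0$. A Poisson variable $n$ of mean $\lambda$ satisfies $\E[nf(n)]=\lambda\E f(n+1)$. Applying this to each coordinate of $\bar n$,
$$
\frac{\E\Gamma(h',\bar nw)}{\theta^*}=\sum_{x\text{ moderate}}y_t(x)w(x)\,\E\KL\Big(\kappa_x\ \Big\|\ \frac{w(x)\kappa_x+WQ}{w(x)+W}\Big).
$$
The function $\lambda\mapsto\KL(\kappa_x\|(1-\lambda)\kappa_x+\lambda Q)$ is convex, non-negative and zero at $0$, so it is non-decreasing. The right side is therefore at least
$$
\E\Big[\one[W\ge K]\sum_xy_t(x)\chi(w(x))D_x(Q)\Big]\ge(1-\eps)\,\frac{g-2/N}{1+3\eps}.
$$
Here we used~\eqref{eq:approx}, the bound $D_x\le K$, and the fact that $g$ is the minimum of~\eqref{eq:cost}. With~\eqref{eq:top}, this proves~\eqref{eq:detect}.

\medskip
There are at most $kN$ steps, and $\eps\log M\le1$. So \eqref{eq:detect}, \eqref{eq:sampled} and~\eqref{eq:half} give
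$$
\E\sum_{\rm steps}g\le\frac k2\log M+O(k).
$$
Comparing with~\eqref{eq:lower}, we get $\log C_0=O(1)$. This is a contradiction if $C_0$ is large.
\end{proof}

It remains to let several teams work in shifts, a device that also appears in~\cite{BEHJMR,MP}.

\begin{proof}[Proof of Theorem~\ref{thm:guard}]
Let $N$ be the larger of $(b\ell)^2$ and a large constant. Apply Lemma~\ref{lem:window} with $T=2J\ell$ and $\Lambda=X\times\{J\ell,\dots,2J\ell\}$. Then $M=O(b\ell L)$, so a team of $O(\sqrt{b\ell}\,L^{16})$ cops starting in $U$ protects $X$ during the second half of these $2J\ell$ rounds. In another $2J\ell$ rounds the cops return to their starting vertices, and they begin again. Four such teams, started $J\ell$ rounds apart, protect $X$ in every round after the first $J\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cycle}}

In this subsection
$$
L=\log p,\qquad\delta=\frac1{100L},\qquad k=2\lceil2500\,\delta^{-3}\rceil.
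$$
We call $P_1,\dots,P_m$ the \emph{strands}.

We use the following operation twice. Let $\Cc$ be a family of disjoint cycles, whose vertex sets are partitioned into subpaths called \emph{segments}. Consider some disjoint paths that have their ends on $\Cc$, and have no other vertex and no edge on $\Cc$. They form the edges of an \emph{auxiliary multigraph} on the segments. Take disjoint cycles in this multigraph, allowing loops and cycles of length two. Each segment on them contains exactly two ends of the chosen paths. To \emph{switch}, delete the edges and vertices strictly between these two ends in each such segment, and add the chosen paths. The result is $2$-regular, so it is again a family of disjoint cycles.

We first obtain many cycles of large total length.

\begin{lemma}\label{lem:insert}
If $m\rho\ge8000kLp$, then $H$ has a family $\Cc_0$ of disjoint cycles, of total length at least $m\rho/(1600kL)$, each of which meets at least $k$ strands.
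\end{lemma}

\begin{proof}
Choose a vertex $u_i$ of $P_i$ at distance at least $\rho$ from another vertex of $P_i$, and let $f_i=d(u_i,\cdot)$. Cut $P_i$ into \emph{pieces} at its vertices on $C$. Each piece is an edge of $C$ or forms a cycle with an arc of $C$, so it has length at most $p$. The \emph{span} of a piece is the closed interval between the least and greatest values of $f_i$ on it. A piece is at least as long as its span.

The spans cover $[0,\rho]$. In a minimal subcover, listed from left to right, the intervals in odd positions are pairwise disjoint, and so are those in even positions. Hence we can select pieces of $P_i$ with pairwise disjoint spans of total length at least $\rho/2$. Do this for each $i$. All selected pieces are disjoint. Grouping them by the length of their spans, we find a power of two $1\le\lambda\le p$ and a family $\Qq$ of $n$ selected pieces, with spans of length in $[\lambda,2\lambda)$, such that
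$$
n\lambda\ge\frac{m\rho}{8L}\ge1000kp.
$$
Since $n\le p$, we have $\lambda>1$, so no member of $\Qq$ is an edge of $C$.

Go around $C$, and close a segment as soon as it has $\lambda$ vertices or contains $100k$ ends of members of $\Qq$. The number of segments is at most
$$
\frac p\lambda+\frac{2n}{100k}+1\le\frac n{40k}.
$$
A segment contains ends of at most two members of $\Qq$ from any one strand $P_i$. Indeed, the values of $f_i$ on the segment lie in an interval of length less than $\lambda$. The span of each such member contains an endpoint of this interval, and these spans are disjoint.

Call an end \emph{marginal} if one of the two subpaths that join it to the ends of its segment meets fewer than $k$ strands. By the last paragraph, at most $4k$ members of $\Qq$ have a marginal end in a given segment. Discard all members with a marginal end. At least $0.9n$ remain, and their auxiliary multigraph has maximum degree at most $100k$.

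Take a maximal family of disjoint cycles in this multigraph, and suppose that it covers $c$ segments. The other segments induce a forest. So $0.9n\le100kc+n/(40k)$, and $c\ge n/(200k)$. Switch along these cycles. The new cycles contain $c$ members of $\Qq$, so their total length is at least $c\lambda\ge m\rho/(1600kL)$. Each new cycle contains an end that is not marginal, together with the part of its segment on one side of it. So it meets at least $k$ strands.
\end{proof}

A \emph{link} of a family $\Cc$ of disjoint cycles is a path that joins two different cycles of $\Cc$ and has no internal vertex on $\Cc$. The strands supply many links.

\begin{lemma}\label{lem:links}
Let $\Cc$ be a family of disjoint cycles in $H$. Let $\Cc'\subseteq\Cc$ consist of $N\ge8$ cycles, each meeting at least $k/2$ strands. Then there are at least $kN/32$ disjoint links of $\Cc$, each with an end on $\Cc'$.
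\end{lemma}

\begin{proof}
For each $Q\in\Cc'$, choose $k/2$ strands that meet it. Call a chosen pair $(Q,P_i)$ \emph{shared} if $P_i$ meets another cycle of $\Cc$, and \emph{private} otherwise.

Suppose that at least $kN/4$ pairs are shared. For each of them, $P_i$ contains a link with an end on $Q$. Each link arises at most twice. Distinct links on one strand can meet only in their ends, so every second one may be taken. This gives at least $kN/16$ disjoint links.

Otherwise at least $kN/4$ pairs are private, and their strands are distinct. Split $\Cc'$ into two classes, each with at least $kN/16$ private pairs. By well-linkedness, there are at least $kN/16$ disjoint paths joining the vertices $y_i$ of the private strands of one class to those of the other. Each of these paths, together with its two strands, is a connected set that meets both classes. No vertex lies in more than two of these sets. By Menger's theorem, there are at least $kN/32$ disjoint paths between the two classes. Each contains a link with an end on the first class.
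\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
Suppose that $m\rho\ge160000\,kLp/\delta$; the right side is $O(pL^5)$. Take $\Cc_0$ from Lemma~\ref{lem:insert}. Its total length $W_0$ is at least $100p/\delta$. The \emph{weight} of a subgraph is the number of its vertices that lie on $\Cc_0$. We construct families $\Cc_j$ of disjoint cycles such that
\begin{enumerate}
\item[(i)] each cycle has weight at least $(3/2)^j$;
\item[(ii)] each cycle meets at least $(1-\delta)^jk$ strands;
\item[(iii)] the total weight is at least $(1-4\delta j)W_0$.
\end{enumerate}
We continue until $(3/2)^j>p$. This happens for some $j\le3L$. The last family is then non-empty, which is a contradiction. Note that $(1-\delta)^j\ge1/2$ throughout.

Suppose that $\Cc_j$ is given and that $w=(3/2)^j\le p$. Call a cycle \emph{light} if its weight is less than $3w/2$, and \emph{heavy} otherwise. As long as the number $N$ of light cycles is at least $\delta W_0/w\ge100$, we perform the following switch. It creates only heavy cycles, so the light cycles are always members of $\Cc_j$.

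On each light cycle, mark one vertex of each strand that it meets. Go around each cycle, and close a segment as soon as its weight exceeds $\delta w$ or, on a light cycle, it contains more than a $\delta$-fraction of the marks. A cycle of weight $x\ge w$ gets at most $x/(\delta w)+1/\delta+1\le3x/(\delta w)$ segments. So there are at most $3W_0/(\delta w)\le3N/\delta^2$ segments in all.

Two distinct segments of the same cycle \emph{conflict} if the cycle is light, or if one of the two arcs strictly between them has weight less than $w$. Each segment conflicts with at most $4/\delta$ others.

Take at least $kN/32$ disjoint links, each with an end on a light cycle, from Lemma~\ref{lem:links}. Select each segment independently with probability $\gamma=\delta/16$. Keep a selected segment if no segment in conflict with it is selected. Each segment is kept with probability between $3\gamma/4$ and $\gamma$, independently for segments of different cycles. So in the auxiliary multigraph induced on the kept segments, the expected number of edges minus the expected number of vertices is at least
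$$
\frac{kN}{32}\cdot\frac{\gamma^2}2-\frac{3\gamma N}{\delta^2}>0.
$$
Hence the auxiliary multigraph has a cycle with no two segments in conflict. Switch along it.

In each segment used, the deleted part does not include the last vertex. So it has weight at most $\delta w$, and on a light cycle it contains at most a $\delta$-fraction of the marks. A light cycle that is used is cut only once. It leaves a path of weight at least $(1-\delta)w$ that meets at least $(1-\delta)^{j+1}k$ strands. A heavy cycle that is used leaves one or more paths, each of weight at least $w$.

Every new cycle contains a link. It therefore contains two of these leftover paths, at least one of them from a light cycle. So it meets at least $(1-\delta)^{j+1}k$ strands, and its weight is at least $2(1-\delta)w\ge3w/2$. In particular, it is heavy.

At least half of the segments used lie on light cycles. So the switch loses weight at most $2\delta w$ for each light cycle that it removes. There are at most $W_0/w$ light cycles in $\Cc_j$, and so all the switches together lose at most $2\delta W_0$. When fewer than $\delta W_0/w$ light cycles remain, we discard them, losing at most a further $3\delta W_0/2$. The resulting family $\Cc_{j+1}$ satisfies (i)--(iii), and the theorem follows.
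\end{proof}

\end{document}
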